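\documentclass[a4paper,11pt]{article}
\usepackage{geometry,amssymb,amsmath,latexsym}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\io}{^{-1}}
\newcommand{\FL}{\mathrm{FL}}
\newcommand{\st}{\mathrm{step}}
\def\le{\leqslant}
\def\ge{\geqslant}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{rem}[prop]{Remark}
\newtheorem{blank}[prop]{\hspace{-0.45em}}
\newenvironment{proof}{\noindent{\bf Proof} }{\hfill$\Box$\medskip}

\begin{document}
\title{\Large\bf Asynchronous combings of groups and\\ linear filling length}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a finitely generated group has an asynchronous combing if and
only if it is finitely presented with linear filling length, and that it then
has an asynchronous bicombing. Hence all polycyclic groups are asynchronously
combable, and an asynchronously combable group need not be of type $FP_3$.
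The combing is built as a homotopy on a covering of the free groupoid on a
Cayley graph.
\end{abstract}

\section*{Introduction}

The problem behind this paper is to determine which groups have an
asynchronous combing. Let $G$ be a group with a finite generating set $X$, and
choose for each $g\in G$ a path $\sigma_g$ from $1$ to $g$ in the Cayley
graph. This choice is an {\em asynchronous combing} if there is a constant $K$
such that, for all $g\in G$ and $x\in X$, the paths $\sigma_g$ and
$\sigma_{gx}$ can be traversed, with pauses allowed, so as to stay within
distance $K$ of each other. It is an {\em asynchronous bicombing} if the same
also holds for $x\sigma_g$ and $\sigma_{xg}$. As in \cite{Br1}, no condition
is placed on the lengths of the paths or on the language of their labels.

Gersten \cite{Ge1} found a necessary condition. The group must be finitely
presented with {\em linear filling length}: a word of length $n$ representing
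$1$ can be reduced to the empty word, using the relations, through words of
length $O(n)$. Our main result is that this condition is sufficient.

\medskip
\noindent{\bf Theorem A} {\em For a finitely generated group $G$ the following
are equivalent:

(i) $G$ has an asynchronous combing;

(ii) $G$ is finitely presented and has linear filling length;

(iii) $G$ has an asynchronous bicombing.}
\medskip

The new implication, from (ii) to (iii), is a case of an estimate valid for
every finite presentation. Write $\FL$ for the filling length function and put
$\Phi(n)=\max_{1\le m\le n}\FL(m)/m$. The {\em width} $W(n)$ of a system of
paths is the best constant $K$, for both kinds of comparison, over elements of
length at most $n$. Precise definitions are in section \ref{procedure}.

\medskip
\noindent{\bf Theorem B} {\em If $G$ has a finite presentation with relators of
length at most $\ell$, where $\ell\ge2$, then $G$ has a system of paths with
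$$W(n)\le 220\,\Phi(44n+154)+2\ell+91\quad\text{for all } n\ge0.$$}

Filling length is much easier to estimate than a combing is to find, and we
obtain the following.

\medskip
\noindent{\bf Corollary C} {\em
(a) For each $m\ge3$ there is an asynchronously bicombable group of type
$F_{m-1}$ which is not of type $FP_m$. For $m=3$, no finite presentation of
this group has a finitely generated module of identities among relations.

(b) Every virtually polycyclic group, and in particular every finitely
generated nilpotent group, is asynchronously bicombable.

(c) Every finitely presented group with at most quadratic Dehn function is
asynchronously bicombable. This includes $SL_n(\Z)$ for $n\ge5$.

(d) There is an asynchronously bicombable group with unsolvable conjugacy
problem.}
\medskip

These statements should be compared with earlier work, much of which is
surveyed in \cite{Re}. Combings came to prominence with automatic groups
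\cite{E}. A group with a synchronous combing, in which no pauses are allowed
before the end of a path, is of type $FP_\infty$ \cite{Al}. Gersten \cite{Ge2}
obtained type $F_3$ from an asynchronous combing with a {\em departure
function}, that is, a bound on the length of a subpath in terms of the
distance between its ends. This covers asynchronously automatic groups. Part
(a) shows that the conclusion fails for general asynchronous combings.

Bridson \cite{Br2} constructed asynchronous combings for many split
extensions. Gilman, Holt and Rees \cite{GiHR} combed several families of
nilpotent groups, among them the unitriangular groups and the groups of class
$2$ with cyclic commutator subgroup or at most three generators. They also
embedded every virtually polycyclic group in a combable group. This left the
question whether all nilpotent or polycyclic groups are themselves
asynchronously combable, which (b) answers. In the cases they treat their
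combings have virtues which ours lack: they are real-time languages, and have
polynomial length for nilpotent groups. We obtain only an exponential length
bound, and say nothing about language classes.

In the synchronous theory there are combable groups which are not bicombable
\cite{Br3}, and a bicombing by quasigeodesics solves the conjugacy problem
\cite{AB}. Theorem A and (d) show that general asynchronous combings behave
differently. To our knowledge the converse of Gersten's theorem, and the
questions answered by Corollary C, have been open until now.

The method has a parallel in work of Brown and Razak Salleh \cite{BRS}. To compute identities
among relations they pass to the free groupoid on the Cayley graph, where a
morphism to a group can be prescribed freely on the edges. They then build a
covering object designed to carry a contracting homotopy, one dimension at a
time. Our construction has three steps.

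\medskip
\noindent(i) {\em A covering which records time}

An asynchronous combing gives a change of time parameter for each edge of the
Cayley graph. These changes amount to a morphism from the free groupoid to the
group of increasing homeomorphisms of $\R$, and nothing requires this morphism
to kill the relators. We choose the morphism first and the paths afterwards.
It determines a covering groupoid whose relevant components are trees. Our
choice is a piecewise linear model of the action of a once-punctured surface
group on the universal cover of the circle, with its Bowen--Series map
\cite{BS}.

\medskip
\noindent(ii) {\em The homotopy in dimension 0}

On the objects of the covering we specify where each path is to be at each
time. These positions are close for neighbouring paths, but may jump a long
way at finitely many times. This step works in every finitely generated group.

\medskip
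\noindent(iii) {\em Extension by one dimension}

The jumps are then filled by paths. Since we are working over trees, only
loops have to be contracted, and never spheres. We contract them by reading a
null-homotopy of small filling length in the transverse direction, which
reverses Gersten's argument. The contractions are spread over blocks whose
depth is proportional to the jump, a device of Whitney type familiar from
Lipschitz extension \cite{LS}.

\medskip
Section \ref{procedure} sets out the procedure and deduces Theorems A and B.
Section \ref{stallings} applies them to the groups of Stallings and Bieri. The
results on which the procedure rests are proved in sections
\ref{arrays}--\ref{trees}, and the final section contains the other examples.

\section{The combing procedure}\label{procedure}

We assume that $X$ is not empty, and write $d$ for the left invariant word
metric on $G$.

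\begin{blank}\label{paths}{\em
A sequence $p=(p_0,\dots,p_l)$ in $G$ is a {\em path} of length $l$ if
$d(p_i,p_{i+1})\le1$ for all $i$. It is {\em trivial} if $l=0$. A
{\em slowing} of a sequence is obtained by repeating terms, that is, by
composing with a nondecreasing surjection of integer intervals. For finite
nonempty sequences $p,q$, let $\rho(p,q)$ be the least $K$ for which they have
slowings of equal length whose corresponding terms are within distance $K$.

If $\mu,\nu$ are nondecreasing surjections onto the same interval, there are
nondecreasing surjections $\mu',\nu'$ with $\mu\mu'=\nu\nu'$. By induction,
any sequences $p^0,\dots,p^n$ can therefore be slowed to a common length so
that, for every $j$, corresponding terms of $p^j$ and $p^{j+1}$ are within
$\rho(p^j,p^{j+1})$. In particular $\rho$ satisfies the triangle inequality.
For products of paths we have
\begin{equation}\label{product}
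\rho(pq,p'q')\le\max\{\rho(p,p'),\rho(q,q')\}.
\end{equation}}
\end{blank}

\begin{blank}{\em
A {\em system of paths} assigns to each $(a,b)\in G\times G$ a path
$\sigma(a,b)$ from $a$ to $b$, with $\sigma(ga,gb)=g\sigma(a,b)$. It is
determined by the paths $\sigma_g=\sigma(1,g)$. Its {\em width} is
$$W(n)=\max\{\rho(\sigma(a,b),\sigma(a',b')):\ d(a,b)\le n,\
d(a,a')+d(b,b')\le1\}.$$
An asynchronous bicombing is a system of bounded width. For an asynchronous
combing we ask only that $\rho(\sigma_g,\sigma_{gx})$ be bounded.}
\end{blank}

\begin{blank}{\em
Given a finite presentation on $X$, a {\em move} on a word is the insertion or
deletion of a subword $xx\io$, $x\io x$ or $r^{\pm1}$, where $x\in X$ and $r$
is a relator. Let $\FL(n)$ be the least integer $M\ge n$ such that every word
of length at most $n$ representing $1$ can be reduced to the empty word by
moves, through words of length at most $M$. The filling length is
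{\em linear} if $\Phi$ is bounded. This agrees with the usual notion
\cite{Gr,Ri}.}
\end{blank}

The construction uses three pieces of data.

\begin{blank}\label{cover}{\em
Put $k=2|X|$, and let $F$ be the free group on letters $y_0,\dots,y_{k-1}$
standing for the generators $(x,1),(1,x)$ of $G\times G$. Their inverses are
also called letters. The group $F$ acts on $G\times G$ by right
multiplication, and the action groupoid is the free groupoid on the Cayley
graph of $G\times G$.

In section \ref{time} we define a right action of $F$ on $\R$ by increasing
homeomorphisms, which is free on the set $J=\Z F$ of translates of integers.
The diagonal action of $F$ on
$$V=G\times G\times\R$$
defines a covering of the free groupoid. We call $v$ and $vy$ {\em adjacent}
when $y$ is a letter. The group $G$ acts by $g(a,b,\tau)=(ga,gb,\tau)$,
commuting with $F$.}
\end{blank}

\begin{blank}\label{psi}{\em
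In section \ref{zero} we construct a $G$-equivariant function $\psi:V\to G$
such that:
\begin{enumerate}
\item[(P1)] $d(\psi v,\psi v')\le5$ when $v,v'$ are adjacent;
\item[(P2)] $d(\psi(a,b,\tau),a)\le2d(a,b)$;
\item[(P3)] for fixed $a,b$, the function $\tau\mapsto\psi(a,b,\tau)$ is a
right continuous step function with finitely many jumps, all in $J$, which
equals $a$ near $-\infty$ and $b$ near $+\infty$.
\end{enumerate}
Let $\psi^-(a,b,\tau)$ be its limit from the left at $\tau$. Since letters act
by increasing homeomorphisms, $\psi^-$ also satisfies (P1) and (P2). Thus
$D(v)=d(\psi^-v,\psi v)$ satisfies $D(a,b,\tau)\le4d(a,b)$.}
\end{blank}

\begin{blank}\label{fill}{\em
Now suppose that $G$ is presented as in Theorem B. Because $F$ acts freely on
$J$, each $F$-orbit in $G\times G\times J$ is a tree under adjacency. These
trees are permuted freely by $G$: if $gv=vu$ with $u\in F$, the last
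coordinate gives $u=1$, and then $g=1$.

Apply Proposition \ref{treeprop} to $\psi^-,\psi$ on one tree from each
$G$-orbit, and translate by $G$. This gives, equivariantly, a path $c(v)$ from
$\psi^-v$ to $\psi v$ for each $v\in G\times G\times J$. It is trivial if
$D(v)=0$, and for adjacent $v,v'$
\begin{equation}\label{close}
\rho(c(v),c(v'))\le220\,\Phi\big(11\max\{D(v),D(v')\}+110\big)+2\ell+91.
\end{equation}}
\end{blank}

\begin{blank}{\bf Proof of Theorem B} {\em
Define
$$\sigma(a,b)=\prod_{\tau\in J}c(a,b,\tau),$$
where the factors are taken in increasing order of $\tau$. By (P3) only
finitely many are nontrivial, and they fit together to give a path from $a$ to
$b$. This system of paths is equivariant.

Let $d(a,b)\le n$ and let $(a',b')=(a,b)y$ for a letter $y$. Choose
$\tau_1<\dots<\tau_r$ in $J$, with $r\ge1$, including every $\tau$ for which
$c(a,b,\tau)$ or $c(a',b',\tau y)$ is nontrivial. Since $y$ acts on $J$ as an
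increasing bijection,
$$\sigma(a,b)=\prod_{i=1}^r c(a,b,\tau_i),\qquad
\sigma(a',b')=\prod_{i=1}^r c(a',b',\tau_iy).$$
Corresponding factors belong to adjacent points of $V$, at both of which
$D\le4(n+1)$. The estimate follows from \eqref{product} and \eqref{close}.}
\hfill$\Box$
\end{blank}

\begin{blank}{\bf Proof of Theorem A} {\em
Theorem B shows that (ii) implies (iii), and clearly (iii) implies (i). That
(i) implies (ii) is Gersten's theorem, whose proof is recalled in Proposition
\ref{gersten}.}\hfill$\Box$
\end{blank}

\section{Identities among relations for the groups of Stallings and Bieri}
\label{stallings}

Papasoglu \cite{Pa} proved that if a finitely presented group has at most
quadratic Dehn function, then all its asymptotic cones are simply connected.
Riley \cite{Ri} proved that a finitely generated group all of whose asymptotic
cones are simply connected is finitely presented with linear filling length.
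So Theorem A gives the first assertion of Corollary C(c). The second follows
because $SL_n(\Z)$ has quadratic Dehn function for $n\ge5$ \cite{Yo}.

Take a direct product of $m\ge3$ free groups of rank two, and let $G_m$ be the
kernel of the morphism to $\Z$ sending all $2m$ standard generators to $1$.
Then $G_m$ is of type $F_{m-1}$ and not of type $FP_m$ \cite{St,Bi}. Its Dehn
function is quadratic, by \cite{DERY} for $m=3$ and \cite{CF} in general.
Hence $G_m$ is asynchronously bicombable.

For a finite presentation $\langle X\mid R\rangle$ of a group $G$, the module
$\pi$ of identities among relations lies in an exact sequence
$$0\to\pi\to(\Z G)^R\to(\Z G)^X\to\Z G\to\Z\to0.$$
If $\pi$ is finitely generated then $G$ is of type $FP_3$, which $G_3$ is not.
This proves Corollary C(a).

\begin{rem}{\em
It may help to see why the usual argument for finite generation does not
apply. By \cite[Theorem A]{BRS}, a choice of paths $\sigma_g$, and of fillings
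for the loops which they form with the edges, gives generators of $\pi$
indexed by $G\times R$. For a combing one uses the ladders between
neighbouring paths as fillings. The generator indexed by $(g,r)$ is then the
boundary of a cone on $r$, and one tries to cut this cone into slices of
bounded size.

Going once round $r$ matches $\sigma_g$ with itself. The slicing works when
this matching shifts time by a bounded amount, as it must if there is a
departure function. In our construction the matching is given by the action on
$\R$ of the word $r$, read in the letters $(1,x)$, and there is no such bound.}
\end{rem}

\section{Filling length and arrays}\label{arrays}

Let $(g_0,\dots,g_n)$ be a path from $1$ to $1$. An {\em array of mesh $K$}
for this loop is a function $H:\{0,\dots,n\}\times\{0,\dots,N\}\to G$, for
some $N$, such that $H(i,0)=g_i$, the value on the other three sides is $1$,
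and horizontally or vertically adjacent entries are within distance $K$.

\begin{lem}\label{arraylem}
If for some integer $K\ge1$ every loop at $1$ has an array of mesh $K$, then
$G$ is finitely presented with linear filling length.
\end{lem}
\begin{proof}
Take as relators all words of length at most $4K$ which represent $1$. Let $w$
be a word of length $n$ representing $1$, and take an array for its loop.
Label the bottom edges of the grid by the letters of $w$ and the other edges
by geodesic words.

Sweep across the squares one at a time, row by row. Each intermediate word is
read along $n$ horizontal edges and at most one vertical edge, and so has
length at most $K(n+1)$. Crossing a square replaces a subword $u$ by $u'$,
where $u\io u'$ is a relator. This is done by inserting that relator after $u$
and cancelling. Thus $w$ is reduced to the empty word through words of length
at most $K(n+5)$.
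\end{proof}

\begin{prop}[Gersten]\label{gersten}
A group with an asynchronous combing is finitely presented with linear filling
length.
\end{prop}
\begin{proof}
After increasing the constant $K$ of the combing, we may assume that $K\ge1$
and that $\sigma_1$ is trivial. Given a loop $(g_0,\dots,g_n)$ at $1$, slow
the paths $\sigma_{g_i}$ simultaneously as in \ref{paths}. Their reverses are
the columns of an array of mesh $K$.
\end{proof}

For the converse we start with short rows and read off the columns. In the
next lemma $G$ is presented as in Theorem B.

\begin{lem}\label{chain}
Let $p,q$ be paths from $a$ to $b$ whose lengths have sum at most $m$, and let
$n\ge1$. There are paths $p=c_0,c_1,\dots,c_n=q$ from $a$ to $b$ with
$$\rho(c_j,c_{j+1})\le 2\FL(m)/n+2\ell+1.$$
\end{lem}
\begin{proof}
We may delete repetitions in $p,q$ and regard them as words read from $a$. Put
$M=2\FL(m)$. Pass from $p$ to $pq\io q$ by inserting cancelling pairs, and
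then to $q$ by reducing $pq\io$. This gives paths $p=w_0,\dots,w_N=q$ from $a$
to $b$, of length at most $M$, in which consecutive paths differ by the
insertion or deletion of a loop of length at most $\ell$. Extend each to
length $M$ by repeating $b$, and write $w_j(i)$ for its $i$th term.

We claim that $d(w_j(i),w_{j+1}(i))\le\ell$. Suppose $w'$ comes from $w$ by
inserting a loop of length $l\le\ell$ at position $t$. For $i\le t$ we have
$w'(i)=w(i)$, and for $i\ge t+l$ we have $w'(i)=w(i-l)$. For $t<i<t+l$, the
points $w(i)$ and $w'(i)$ are within $i-t$ and $t+l-i$ respectively of $w(t)$.
This proves the claim.

For $0\le i\le M$ let $e_i$ be the sequence
$$w_0(0),\dots,w_0(i),\ w_1(i),\dots,w_N(i),\ w_N(i+1),\dots,w_N(M).$$
Then $e_M$ is a slowing of $p$ and $e_0$ is a slowing of $q$. Matching
$w_j(i)$ with $w_j(i+1)$ for all $j$, and the common initial and final parts
with themselves, gives $\rho(e_i,e_{i+1})\le1$. Join consecutive terms of
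$e_i$ by geodesics to obtain a path $\bar e_i$. By the claim,
$\rho(e_i,\bar e_i)\le\ell$. For $0<j<n$ take
$c_j=\bar e_{M-\lfloor jM/n\rfloor}$, and apply the triangle inequality.
\end{proof}

\section{A covering of the free groupoid}\label{time}

We now define the action promised in \ref{cover}. Recall that $k\ge2$ is even.
Write $y_{j+k}=y_j\io$, with indices modulo $2k$, and put
$I_j=[j,j+1)+2k\Z$. These $2k$ sets partition $\R$.

For $0\le j<k$, let $y_j$ act by the homeomorphism which commutes with
translation by $2k$ and restricts to increasing affine bijections
$$[j,\,j+1]\to[j+k+1,\,j+3k],\qquad [j+1,\,j+2k]\to[j+3k,\,j+3k+1].$$
Since $F$ is free this defines a right action. The letter $y_j$ maps $I_j$
onto the complement of $I_{j+k}$, and so its inverse maps $I_{j+k}$ onto the
complement of $I_j$.

Put $y(\tau)=y_j$ for $\tau\in I_j$. The preceding observation says that, for
every $\tau\in\R$ and every letter $y$,
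\begin{equation}\label{pingpong}
\text{exactly one of}\quad y=y(\tau),\quad y\io=y(\tau y)\quad\text{holds.}
\end{equation}
Define $\theta:\R\to\R$ by $\theta\tau=\tau\,y(\tau)$. By \eqref{pingpong},
one of $\tau$ and $\tau y$ is always the image of the other under $\theta$.

\begin{prop}
The group $F$ acts freely on $J=\Z F$.
\end{prop}
\begin{proof}
For an integer $z$ we have $\theta z=z+k+1$ if its residue modulo $2k$ lies in
$[0,k)$, and $\theta z=z-3k+1$ otherwise. In both cases the residue increases
by $k+1$, which is prime to $2k$ because $k$ is even. So $2k$ successive
iterates meet each residue once, and
$$\theta^{2k}z=z+k(k+1)+k(1-3k)=z-2k(k-1).$$
Thus every integer has infinite forward orbit under $\theta$. By
\eqref{pingpong} this property passes from $\tau$ to $\tau y$, so it holds
throughout $J$.

Suppose that a nontrivial element fixes a point of $J$. After conjugating, a
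nonempty cyclically reduced word $u_1\cdots u_r$ fixes some $\tau_0\in J$. Put
$\tau_i=\tau_0u_1\cdots u_i$, with indices modulo $r$. Call $i$ {\em forward}
if $u_i=y(\tau_{i-1})$, and {\em backward} if $u_i\io=y(\tau_i)$. By
\eqref{pingpong} each index is of exactly one kind. If $i$ were backward and
$i+1$ forward, we should have $u_{i+1}=u_i\io$. Hence all indices are of the
same kind, and $\tau_0$ is periodic under $\theta$. This is a contradiction.
\end{proof}

For $N\ge0$ let $J_N$ be the union of the sets $\Z u$ for $u\in F$ of length
at most $N$. It is a closed discrete subset of $\R$, contained in $J$.

\begin{lem}\label{itinerary}
If $\tau'<\tau''$ are consecutive points of $J_N$, then the integer parts
$\lfloor\theta^i\tau\rfloor$, for $0\le i\le N$, are constant on
$[\tau',\tau'')$. Also $|\theta^i\tau-\tau|\le3ki$ for all $\tau$ and $i$.
\end{lem}
\begin{proof}
On this interval $\lfloor\tau u\rfloor$ is constant for every $u$ of length at
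most $N$. Since $y(\tau)$ depends only on $\lfloor\tau\rfloor$, induction
gives $\theta^i\tau=\tau u_i$ there, for a word $u_i$ of length $i$ which does
not depend on $\tau$. The last assertion holds because each letter moves
points by at most $3k$.
\end{proof}

\section{The homotopy in dimension 0}\label{zero}

In this section $G$ is any finitely generated group. For $v=(a,b,\tau)\in V$
write
$$\alpha v=a,\qquad\beta v=b,\qquad|v|=d(a,b),\qquad\theta v=v\,y(\tau),$$
and put $v_i=\theta^iv$. Passing from $v$ to $\theta v$ changes each of
$\alpha v$, $\beta v$ and $|v|$ by at most $1$. By \eqref{pingpong}, of any
two adjacent points one is the image of the other under $\theta$.

We think of $\dots,v_2,v_1$ as the past of $v$. A pursuer with speed $5$
chases either $\alpha$ or $\beta$, and $\psi v$ is its present position. Each
chase of $\alpha$ will last long enough to succeed, and this makes the remote
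past irrelevant.

Call $v$ {\em early} if $\tau<0$. Call $v$ {\em held} if there is an $i\ge0$
such that $v_i$ is early and $2i\le|v_i|$, and call it {\em released}
otherwise. This alternative is the {\em type} of $v$. Early points are held.
Since $|v_i|\le|v|+i$, only indices $i\le|v|$ matter in the definition.

For $g,h\in G$ choose, equivariantly, a geodesic from $g$ to $h$. Let
$\st(g,h)$ be the point on it at distance $\min\{5,d(g,h)\}$ from $g$.

Let $m=m(v)\ge1$ be the least index for which $v_m$ and $v$ have different
types, with $m=\infty$ if there is none. We define $\psi$ first on released
points and then on held points.
\begin{itemize}
\item Let $v$ be released. If $m=\infty$ put $\psi v=\beta v$. Otherwise put
$z_m=\alpha v_m$ and $z_i=\st(z_{i+1},\beta v_i)$ for $i=m-1,\dots,0$, and let
$\psi v=z_0$.
\item Let $v$ be held. If $m=\infty$ put $\psi v=\alpha v$. Otherwise put
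$z_m=\psi v_m$ and $z_i=\st(z_{i+1},\alpha v_i)$ for $i=m-1,\dots,0$, and let
$\psi v=z_0$.
\end{itemize}

\begin{prop}
The function $\psi$ is $G$-equivariant and satisfies (P1)--(P3) of \ref{psi}.
\end{prop}
\begin{proof}
Equivariance is clear. At each step the target moves by at most $1$, so the
distance to it falls by at least $4$ or becomes $0$. For released $v$ with $m$
finite this gives
\begin{equation}\label{released}
d(\psi v,\beta v)\le\max\{0,|v_m|-4m\}\le\max\{0,|v|-3m\}.
\end{equation}
Hence $d(\psi v,\alpha v)\le2|v|$ for all released $v$. Applying this to
$v_m$, we obtain for held $v$ with $m$ finite
\begin{equation}\label{held}
d(\psi v,\alpha v)\le\max\{0,2|v_m|-4m\}\le\max\{0,2|v|-2m\}.
\end{equation}
This proves (P2). It also shows that
\begin{equation}\label{caught}
\text{if } m>|v|, \text{ then }
\psi v=\begin{cases}\beta v&\text{if $v$ is released,}\\
\alpha v&\text{if $v$ is held.}\end{cases}
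\end{equation}

For (P1) it is enough to compare $v$ with $u=\theta v$. If $m(v)=\infty$,
their images under $\psi$ are within distance $1$. If $m(v)$ is finite, it is
enough to show that $\psi u$ is the point $z_1$ in the definition of $\psi v$.
This is immediate from the definitions unless $v$ is released and $u$ is held.
In that case $z_1=\alpha u$, and we must prove $\psi u=\alpha u$.

We may assume that $m'=m(u)$ is finite, so that $u_{m'-1}$ is held and
$u_{m'}$ is released. If an index $i\ge1$ showed $u_{m'-1}$ to be held, then
$i-1$ would show $u_{m'}$ to be held. So $u_{m'-1}=v_{m'}$ is itself early.
Since $v$ is released, it follows that $|v_{m'}|<2m'$, whence
$|u_{m'}|\le2m'$. The first inequality of \eqref{held}, applied to $u$, now
gives $\psi u=\alpha u$.

For (P3), fix $a,b$ and put $n=d(a,b)$. By the {\em data up to $j$} we mean
the integers $\lfloor\theta^i\tau\rfloor$ for $i\le j$. For each $i\le j$ they
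determine $\alpha v_i$, $\beta v_i$, and whether $v_i$ is early. The type of
$v_i$ is determined by the data up to $i+|v_i|\le n+2i$. So the types of
$v_0,\dots,v_n$ are determined by the data up to $3n$.

If these types all agree, then $\psi v$ is given by \eqref{caught}. Otherwise
$m\le n$ is known. It follows that for released $v$ the data up to $3|v|$
determine $\psi v$. For held $v$ with $m\le n$ we also need $\psi v_m$, which
is determined by the data up to $m+3|v_m|\le7n$.

By Lemma \ref{itinerary}, $\psi(a,b,\tau)$ is therefore constant on each
interval $[\tau',\tau'')$ between consecutive points of $J_{7n}$. If
$\tau<-21kn$, then $v_0,\dots,v_n$ are early and hence held, so $\psi v=a$ by
\eqref{caught}. If $\tau\ge21kn$, then none of $v_0,\dots,v_{3n}$ is early, so
$v_0,\dots,v_n$ are released and $\psi v=b$. Thus all jumps lie in the finite
set $J_{7n}\cap[-21kn,21kn]$.
\end{proof}

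\section{Homotopies over trees}\label{trees}

Let $G$ be presented as in Theorem B. The next result supplies the paths used
in \ref{fill}.

\begin{prop}\label{treeprop}
Let $f,f'$ be functions from the vertices of a tree $T$ to $G$, each sending
adjacent vertices to points within distance $5$. Put $D(t)=d(ft,f't)$. There
are paths $c(t)$ from $ft$ to $f't$, trivial when $D(t)=0$, such that for
adjacent $t,t'$
$$\rho(c(t),c(t'))\le220\,\Phi\big(11\max\{D(t),D(t')\}+110\big)+2\ell+91.$$
\end{prop}
\begin{proof}
Choose a root of $T$, and extend $f,f'$ over the edges by geodesics. Let
$\gamma(t)$ be a geodesic from $ft$ to $f't$. If $t$ is a descendant of $u$
and $p$ is a path from $fu$ to $f'u$, put
$$p^t=f([t,u])\;p\;f'([u,t]),$$
where $[t,u]$ is the arc in $T$ from $t$ to $u$. This is a path from $ft$ to
$f't$.

Let $\nu(t)=1+\lfloor D(t)/20\rfloor$, so that
$20(\nu(t)-1)\le D(t)<20\nu(t)$. Mark the root and, whenever $u$ is marked,
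mark its descendants at distance exactly $\nu(u)$. The {\em block} of a marked
vertex $u$ consists of $u$ and its descendants at distance less than $\nu(u)$.
The blocks partition the vertices. As $D$ changes by at most $10$ along an
edge,
\begin{equation}\label{block}
D(t)\ge10(\nu(u)-1)\quad\text{for $t$ in the block of $u$.}
\end{equation}

For the root $u$ put $q(u)=\gamma(u)$. For any other marked vertex $u$, let
$w$ be its nearest marked proper ancestor and put $q(u)=\gamma(w)^u$. In the
second case
$$20\nu(u)>D(u)\ge D(w)-10\nu(w)\ge10\nu(w)-20,$$
so $\nu(w)\le2\nu(u)+1\le3\nu(u)$. The length of $q(u)$ is at most
$D(w)+10\nu(w)<30\nu(w)$. In both cases, then, $q(u)$ has length at most
$90\nu(u)$, while $\gamma(u)$ has length less than $20\nu(u)$. Lemma
\ref{chain}, with $n=\nu(u)$ and $m=110\nu(u)$, gives paths
$$q(u)=c_{u,0},\ c_{u,1},\ \dots,\ c_{u,\nu(u)}=\gamma(u)$$
from $fu$ to $f'u$, with consecutive paths at $\rho$-distance at most
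$$K_u=220\,\Phi(110\nu(u))+2\ell+1.$$

For $t$ in the block of $u$, at distance $i$ from $u$, set
$c(t)=(c_{u,i})^t$. Let $t'$ be a child of $t$. Then
$c(t')=(c_{u,i+1})^{t'}$. This is the definition if $i+1<\nu(u)$, and if
$i+1=\nu(u)$ then $t'$ is marked and both sides equal $q(t')$. So $c(t')$ is
obtained from $c(t)$ by replacing $c_{u,i}$ with $c_{u,i+1}$ and adding a path
of length at most $5$ at each end. By \eqref{product} and \eqref{block},
$$\rho(c(t),c(t'))\le\max\{5,K_u\}\le220\,\Phi(11D(t)+110)+2\ell+1.$$

Finally suppose that $D(t)=0$. By \eqref{block} the block containing $t$ has
$\nu(u)=1$, so $t=u$ and $c(t)=q(t)$ is a loop of length at most $90$. Its
$\rho$-distance from the trivial path at $ft$ is at most $45$. Replacing all
these loops by trivial paths increases the bound by at most $90$.
\end{proof}

This completes the proofs of all the statements used in section
\ref{procedure}.

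\begin{rem}{\em
When the filling length is linear, the length of $\sigma(a,b)$ can be taken at
most exponential in $n=d(a,b)$. Each set $\Z u$ has $2k$ points in each period
of length $2k$, so $J_{7n}\cap[-21kn,21kn]$ has at most exponentially many
points. In Lemma \ref{chain} we may take the words $w_j$ to be distinct. Then
$N$, and hence the length of each $c_j$, is at most exponential in $m$. By
\eqref{block}, the factors of $\sigma(a,b)$ involve only values $m=O(n)$. Thus
every asynchronously combable group has an asynchronous bicombing of at most
exponential length.}
\end{rem}

\section{Examples}\label{examples}

\subsection{Polycyclic groups}

Corollary C(b) follows from Theorem A and the next proposition. For nilpotent
groups the proposition is in \cite{Ri,GeHR}. The expectation of such a bound
for Lie groups goes back to Gromov \cite{Gr}. We give a proof because we do
not know a reference covering all polycyclic groups.

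We use three known facts.
\begin{enumerate}
\item A polycyclic group has a subgroup of finite index which is a cocompact
lattice in a connected, simply connected soluble Lie group
\cite[Chapters III and IV]{Ra}.
\item A connected Lie group is quasi-isometric to a connected, simply
connected Lie group whose Lie algebra has a full flag of ideals
\cite[Lemma 6.7]{Co}.
\item (Mountain climbing \cite{Wh}.) If $h_1,h_2:[0,1]\to[0,1]$ are piecewise
linear, nowhere locally constant, and fix $0$ and $1$, then there are
continuous $\chi_1,\chi_2:[0,1]\to[0,1]$ fixing $0$ and $1$ with
$h_1\chi_1=h_2\chi_2$.
\end{enumerate}

\begin{prop}
A virtually polycyclic group $G$ has linear filling length.
\end{prop}
\begin{proof}
By the first two facts, $G$ is quasi-isometric to a connected, simply
connected Lie group $S$ whose Lie algebra has a basis $e_1,\dots,e_r$ in which
every initial segment spans an ideal. Let $B$ be the cube $[-1,1]^r$ in this
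basis. Give $S$ the word metric of $\exp B$, which is a compact symmetric
neighbourhood of $1$.

A {\em string} of length $m$ is an element $u=(u_1,\dots,u_m)$ of $B^m$. Its
{\em value} is $\exp u_1\cdots\exp u_m$, and it is {\em closed} if its value
is $1$. Strings are multiplied by juxtaposition, and $u\io=(-u_m,\dots,-u_1)$.
For closed strings of length at most $M$, write $u\simeq_Mu'$ if, after zeros
are inserted to bring both to length $M$, they are joined by a continuous
family of closed strings of length $M$. The positions of the zeros do not
matter, since $((1-s)x,sx)$ joins $(x,0)$ to $(0,x)$ with constant value. So
$\simeq_M$ is an equivalence relation. For any string $u$ of length $m$, the
family $(su)(su)\io$ shows that $uu\io\simeq_{2m}\emptyset$.

{\em Claim. There is an integer $C\ge1$ such that $u\simeq_{Cm}\emptyset$ for
every closed string $u$ of length $m\ge1$.}

We use induction on $r$, the case $r=0$ being trivial. The subgroup
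$A=\exp(\R e_1)\cong\R$ is closed and normal. The quotient $S/A$ satisfies the
claim, with a constant $C'$, for the cube spanned by the images of
$e_2,\dots,e_r$.

Given a closed string $u$, first shrink the $e_1$-coordinates of its entries
to zero. Then follow a contraction of its image in $S/A$, keeping those
coordinates zero. This gives a continuous family $p(s)$, $0\le s\le1$, of
strings of length $C'm$, from $u$ (with zeros inserted) to the zero string.
The value of $p(s)$ is $\exp(h(s)e_1)$, where $h$ is continuous and
$h(0)=h(1)=0$.

Choose a piecewise linear, nowhere locally constant function $h'$ within $1$
of $h$ and vanishing at $0$ and $1$. By appending the entry $(h'(s)-h(s))e_1$
to $p(s)$, we may assume that $h=h'$ and that the strings have length
$M=C'm+1$. Now $h$ has finitely many zeros.

Let $s_0<s_1$ be consecutive zeros, and let $|h|$ attain its maximum on
$[s_0,s_1]$ at $s_*$. Mountain climbing gives continuous paths $\chi_1$ from
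$s_0$ to $s_*$ and $\chi_2$ from $s_1$ to $s_*$ with $h\chi_1=h\chi_2$. The
strings $p(\chi_1(t))\,p(\chi_2(t))\io$ are closed, and so
$$p(s_0)p(s_1)\io\simeq_{2M}p(s_*)p(s_*)\io\simeq_{2M}\emptyset.$$
It follows that
$$p(s_0)\simeq_{3M}p(s_0)p(s_1)\io p(s_1)\simeq_{3M}p(s_1).$$
By transitivity $u\simeq_{3M}\emptyset$, and the claim holds with $C=3(C'+1)$.

Now choose mutually quasi-inverse quasi-isometries $\eta:G\to S$ and
$\eta':S\to G$ preserving $1$. There is an integer $\lambda$ such that the
$\eta$-images of points within distance $1$ are within distance $\lambda$. A
loop $(g_0,\dots,g_n)$ at $1$ in $G$ therefore gives a closed string of length
$\lambda n$ whose first $\lambda i$ entries have value $\eta(g_i)$. Insert
$C-1$ zeros after each entry, and contract the result as in the claim.

By uniform continuity we can select finitely many strings in this contraction,
including the first and the last, so that corresponding initial segments of
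consecutive strings have values within distance $1$. Let $H(i,j)$ be the image
under $\eta'$ of the value of the first $C\lambda i$ entries of the $j$th
string. With the given loop adjoined as bottom row, this is an array whose
mesh is bounded independently of the loop. Lemma \ref{arraylem} completes the
proof.
\end{proof}

\subsection{The conjugacy problem}

Bridson \cite{Br4} constructed a synchronously combable group with unsolvable
conjugacy problem. A synchronous combing is in particular an asynchronous
combing, so by Theorem A this group has an asynchronous bicombing. This proves
Corollary C(d).

\end{document}
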